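\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{remark}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\de}{\,\mathrm d}
\newcommand{\del}{\partial}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CN}{\mathcal N}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CW}{\mathcal W}
\newcommand{\RL}{\mathrm L}
\newcommand{\RW}{\mathrm W}
\newcommand{\RC}{\mathrm C}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A criterion for Weyl's law for the Steklov problem]{A necessary and sufficient condition for Weyl's law for the Steklov problem on rough domains}
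\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weyl's law for the Steklov problem is known for Lipschitz domains and for surfaces whose boundary conformal factor is in $\RL\log\RL$. We determine, in every dimension, exactly which domains with rectifiable boundary satisfy it. The criterion involves the capacities of disjoint boundary sets, and for surfaces it takes an explicit form in terms of harmonic measure. As an application, Weyl's law holds in dimension $d\ge3$ for boundaries of Sobolev class $\RW^{1,2(d-1)}$, and this exponent is optimal. We also show that Weyl's law can fail when the spectrum is discrete, which answers a question of Karpukhin, Lagac\'e and Polterovich.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Steklov asymptotics on rough domains}
Throughout, $\Omega$ is a relatively compact domain in a smooth Riemannian manifold of dimension $d=n+1\ge2$, and $\mu$ is the Hausdorff measure $\CH^n$ restricted to $\del\Omega$. We study the number $N(\sigma)$ of eigenvalues below $\sigma$ of the Steklov problem
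\[
\begin{cases}
\Delta u=0&\text{in }\Omega,\\
\del_\nu u=\sigma u&\text{on }\del\Omega,
\end{cases}
\]
understood in the variational sense of Section \ref{sec:var}. \emph{Weyl's law} is the statement that
\begin{equation}\label{eq:weyl}
N(\sigma)=W\sigma^n+o(\sigma^n),\qquad W=c_n\,\mu(\del\Omega),\quad c_n=(2\pi)^{-n}\operatorname{Vol}(\mathbb B^n).
\end{equation}
It was proved by Sandgren \cite{San} for $\RC^2$ boundaries and by Agranovich \cite{Agr} for piecewise $\RC^1$ boundaries. Karpukhin, Lagac\'e and Polterovich \cite{KLP} obtained it for surfaces whose boundary conformal factor is in $\RL\log\RL$, and in particular for Lipschitz surfaces. Rozenblum \cite{Roz} then proved it for Lipschitz domains in all dimensions. Some condition is needed, since a sharp outward cusp creates essential spectrum \cite{NT}. It is asked in \cite[Section 4]{KLP} whether \eqref{eq:weyl} can fail when the spectrum is discrete.

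We say that $\del\Omega$ is of class $\RW^{1,p}$ if near each boundary point, in some smooth chart, $\Omega$ is the subgraph of a continuous function in $\RW^{1,p}(\R^n)$. The Lipschitz case is $p=\infty$.

\begin{theorem}\label{thm:sob}
\textup{(1)} If $d\ge3$ and $\del\Omega$ is of class $\RW^{1,2(d-1)}$, then \eqref{eq:weyl} holds.

\textup{(2)} For every $d\ge2$ there is a bounded domain in $\R^d$, with boundary of class $\RW^{1,p}$ for all $p<2(d-1)$, whose Steklov spectrum is discrete and does not satisfy \eqref{eq:weyl}.
\end{theorem}

Our main results, Theorems \ref{thm:cap} and \ref{thm:surf}, are more general: they give necessary and sufficient conditions for \eqref{eq:weyl}. As in the method of Birman and Solomyak \cite{BS}, we split the problem into a regular part and a remainder. We show that the boundary always contributes the expected number of eigenvalues once a set of small measure is removed. The contribution of the small set is then bounded from both sides by capacities or by harmonic measure.

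\subsection{The capacitary criterion}

\begin{defi}
The domain $\Omega$ has \emph{rectifiable boundary} if $0<\mu(\del\Omega)<\infty$ and $\mu$-almost every point belongs to the reduced boundary. Equivalently, its De Giorgi perimeter is positive, finite and equal to $\CH^n(\del\Omega)$.
\end{defi}

No cone condition, extension property or trace inequality is assumed. Put $\CW=\RC(\overline\Omega)\cap\RW^{1,2}(\Omega)$, and for $u\in\CW$ and $\sigma\ge1$ let
\[
\CE(u)=\int_\Omega|\nabla u|^2,\qquad \|u\|_\sigma^2=\CE(u)+\sigma\int_{\del\Omega}u^2\de\mu .
\]
The \emph{capacity} of a compact set $K\subset\del\Omega$ is
\[
\cp_\sigma K=\inf\{\|u\|_\sigma^2: u\in\CW,\ u\ge1\text{ on }K\}\ \ge\ \sigma\mu(K).
\]
A \emph{disjoint family} is a finite or countable family of pairwise disjoint compact subsets of $\del\Omega$ of positive measure.

\begin{theorem}\label{thm:cap}
Let $d\ge2$ and let $\Omega$ have rectifiable boundary. Then $\liminf_{\sigma\to\infty}\sigma^{-n}N(\sigma)\ge W$, and the following are equivalent.
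\begin{enumerate}
\item[(a)] Weyl's law \eqref{eq:weyl} holds.
\item[(b)] Every disjoint family $(K_j)$ satisfies
\[
\sum_j\Big(\frac{\mu(K_j)}{\cp_\sigma K_j}\Big)^d=o(\sigma^{-1})\qquad\text{as }\sigma\to\infty .
\]
\end{enumerate}
If $d\ge3$, they are also equivalent to the following.
\begin{enumerate}
\item[(c)] Every disjoint family $(K_j)$ satisfies
\[
\#\{j:\cp_1K_j<\sigma\,\mu(K_j)\}=o(\sigma^{d-1})\qquad\text{as }\sigma\to\infty .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Ratios of measure to capacity were used by Maz'ya \cite{Maz} to characterise bounded and compact embeddings. Theorem \ref{thm:cap} is an analogue for Weyl's law. For estimates of individual eigenvalues by capacities or by disjoint sets, see \cite{GNY,HM,HS}.
\end{remark}

\subsection{An explicit criterion for surfaces}
By a \emph{surface with rectifiable boundary} we mean a two-dimensional $\Omega$ such that $\overline\Omega$ is a topological surface with boundary $\del\Omega$, consisting of finitely many disjoint rectifiable Jordan curves. These are the surfaces of finite perimeter considered in \cite{KLP}. Their perimeter equals their boundary length (see \cite{ACMM}; the statement is local), so Theorem \ref{thm:cap} applies to them.

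Cut each boundary curve at an arbitrary point and bisect it repeatedly by arc length. The resulting half-open arcs are called \emph{dyadic}. Let $\omega$ be the harmonic measure of $\Omega$ with a fixed pole. For a dyadic arc $J$ with halves $J'$ and $J''$, put
\[
a_J=\mu(J)\,\Big|\log\frac{\omega(J')}{\omega(J'')}\Big| .
\]

\begin{theorem}\label{thm:surf}
A surface with rectifiable boundary satisfies Weyl's law \eqref{eq:weyl} if and only if
\begin{equation}\label{eq:crit}
\#\{J: a_J>t\}=o(t^{-1})\qquad\text{as }t\to0 .
\end{equation}
\end{theorem}

We show in Section \ref{sec:llogl} that the $\RL\log\RL$ hypothesis of \cite{KLP} implies \eqref{eq:crit} and is strictly stronger.

\subsection{Variational setting and small boundary sets}\label{sec:var}
As in \cite{Maz,AtE,KLP}, the energy space $H$ is the completion of the test functions in the norm $\|\cdot\|_1$. Our test functions are those in $\CW$, so they are continuous up to the boundary. Restriction to $\del\Omega$ extends to a contraction $T:H\to\RL^2(\mu)$ with dense range. The Dirichlet-to-Neumann operator $\Lambda\ge0$ is defined by $(1+\Lambda)^{-1}=TT^*$, and $\|\Lambda^{1/2}Tu\|^2\le\CE(u)$ for $u\in\CW$. By definition, $N(\sigma)$ is the rank of $\one_{[0,\sigma)}(\Lambda)$, which may be infinite. It is the supremum of the dimensions of subspaces of $\CW$ whose nonzero elements satisfy $\CE(u)<\sigma\int u^2\de\mu$.

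For a Borel set $E\subset\del\Omega$, let $\CN(t;E)$ be the rank of the spectral projection of $\one_ETT^*\one_E$ for $(t,\infty)$. It is the least codimension of a subspace of $\CW$ on which $\int_Eu^2\de\mu\le t\|u\|_1^2$. Put
\[
D(E)=\limsup_{t\to0}t^n\CN(t;E).
\]
Intersecting subspaces gives
\begin{equation}\label{eq:subadd}
D(E_1\cup E_2)\le2^n\big(D(E_1)+D(E_2)\big).
\end{equation}
Both criteria rest on the following reduction.

\begin{prop}\label{prop:red}
Let $\Omega$ have rectifiable boundary. Then $\liminf\sigma^{-n}N(\sigma)\ge W$, and the following are equivalent.
\begin{enumerate}
\item[(i)] Weyl's law \eqref{eq:weyl} holds.
\item[(ii)] $D(E)\to0$ as $\mu(E)\to0$.
\item[(iii)] For every $\delta>0$ there is $\eta>0$ with the following property. If $\mu(E)<\eta$, then for all large $\sigma$ the inequality $\sigma\int_Eu^2\de\mu\le\delta\|u\|_\sigma^2$ holds on a subspace of $\CW$ of codimension at most $\delta\sigma^n$.
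\end{enumerate}
\end{prop}

\subsection*{Plan of the paper}
Proposition \ref{prop:red} is proved in Section \ref{sec:loc}, Theorem \ref{thm:cap} in Section \ref{sec:cap}, and Theorem \ref{thm:surf} in Section \ref{sec:surf}. The examples in Section \ref{sec:ex} yield Theorem \ref{thm:sob}. Section \ref{sec:rem} compares our criterion with that of \cite{KLP}. We write $C$ and $c$ for positive constants that may depend on $\Omega$, and $\|\cdot\|_{S_p}$ for the Schatten norms.

\section{Localisation and small boundary sets}\label{sec:loc}

\subsection{Flat pieces of the boundary}
We use two facts from geometric measure theory. The first is De Giorgi's structure theorem \cite[Section 5.7]{EG}. Up to a null set, $\del\Omega$ is a countable union of compact subsets of $\RC^1$ hypersurfaces. At almost every point, the blow-ups of $\Omega$ converge to a half-space bounded by the tangent plane, and those of $\mu$ converge to the area measure of that plane. The second is the projection inequality \cite[2.10.25]{Fed}: in a chart, for a unit vector $e$ and a Borel function $g\ge0$,
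\begin{equation}\label{eq:slice}
\int_{e^\perp}\ \sum_{y\in\del\Omega\cap(w+\R e)}g(y)\de w\le\int_{\del\Omega}g\de\CH^n .
\end{equation}
In particular, almost every line in a given direction meets $\del\Omega$ in a finite set.

Fix a small $\eps>0$, and let $B\subset\R^d$ be the unit ball centred at $-2e_d$. Cut the compact sets above into small pieces and straighten the hypersurfaces. We obtain finitely many compact sets $F_i\subset\del\Omega$, lying in pairwise disjoint $\RC^1$ charts, whose union $F$ satisfies $\mu(\del\Omega\setminus F)<\eps$, and such that in each chart the following hold.
\begin{enumerate}
\item[(F1)] The metric is within a factor $1+\eps$ of the Euclidean one, and $F_i\subset\{x_d=0\}$.
\item[(F2)] As $r\to0$, uniformly in $x\in F_i$, the sets $(\Omega-x)/r$ converge locally in measure to $\{x_d<0\}$, and the measures $\CH^n$ on their boundaries converge weakly to Lebesgue measure on $\{x_d=0\}$.
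\item[(F3)] The volume of $Z_h(x)=\{z\in B:(x,x+hz]\not\subset\Omega\}$ tends to $0$ as $h\to0$, uniformly in $x\in F_i$.
\end{enumerate}
Indeed, by Egorov's theorem it is enough to have convergence for almost every $x$, and only (F3) needs an argument. For almost every $(x,z)$, the segment $(x,x+hz]$ misses $\del\Omega$ when $h$ is small. Such a segment lies in $\Omega$ as soon as $x+hz$ does, and the volume of $\{z\in B:x+hz\notin\Omega\}$ tends to $0$ by (F2).

We compute in these charts with the Euclidean metric, at the cost of factors $1+O(\eps)$. Let $R$ be large, depending on $\eps$, and put $a=R/\sigma$. Let $\CQ$ be the set of cubes of the grid $a\mathbb Z^n\subset\{x_d=0\}$, in all charts, that meet $F$. Since $F$ is compact,
\begin{equation}\label{eq:cubes}
\#\CQ=\big(\mu(\del\Omega)+O(\eps)\big)(\sigma/R)^n\qquad\text{for large }\sigma .
\end{equation}
In the next two lemmas $C$ does not depend on $\eps$.

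\begin{lemma}\label{lem:low}
For large $\sigma$ there are $M\ge(W-C\eps)\sigma^n$ functions $u_j\in\CW$, orthonormal in $\RL^2(\mu)$, such that $\CE(u)\le(1+C\eps)\sigma\int u^2\de\mu$ on their span, and
\[
\sum_j\big(1-\sigma^{-1}\CE(u_j)\big)\ge(W/d-C\eps)\sigma^n,\qquad \sum_ju_j^2\le C\sigma^n .
\]
\end{lemma}

\begin{proof}
For $\xi\in\frac\pi R\{1,2,\dots\}^n$ with $e_\xi:=|\xi|\coth(R|\xi|)<1$, let
\[
g_\xi(x)=\Big(\frac2R\Big)^{n/2}\frac{\sinh(|\xi|(R-|x_d|))}{\sinh(|\xi|R)}\prod_{i=1}^n\sin(\xi_ix_i)
\]
on $[0,R]^n\times[-R,R]$, extended by zero. These Lipschitz functions are orthonormal on $\{x_d=0\}$, and their energy matrix in $\{x_d<0\}$ is $\operatorname{diag}(e_\xi)$. As $R\to\infty$, their number is $(c_n+o(1))R^n$ and $\sum(1-e_\xi)=(c_n/d+o(1))R^n$. Also $\sum g_\xi^2\le C$.

Rescale the $g_\xi$ to each box $q\times[-a,a]$, $q\in\CQ$. Functions from different boxes are orthogonal for both forms. By (F2), in each box the Gram matrices of $\sigma^n\int u^2\de\CH^n$ and $\sigma^{n-1}\CE(u)$ tend to the identity and to $\operatorname{diag}(e_\xi)$, uniformly in $q$. It remains to orthonormalise within each box and use \eqref{eq:cubes}.
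\end{proof}

\begin{lemma}\label{lem:up}
For large $\sigma$ there is a subspace of $\CW$ of codimension at most $(W+C\eps)\sigma^n$ on which
\[
\int_Fu^2\de\mu\le(1+C\eps)\sigma^{-1}\CE(u)+\eps\int_{\del\Omega}u^2\de\mu .
\]
\end{lemma}

\begin{proof}
Let $h=\eps^2/\sigma$, and fix $0\le\phi\in\RC_c^\infty(B)$ with integral $1$. Given $u\in\CW$, let $\tilde u=u\one_\Omega$, and define near $F$ the smooth function
\[
v(x)=\int\phi(z)\,\tilde u(x+hz)\de z .
\]
All terms $o(\cdot)$ below refer to $\sigma\to\infty$ and are uniform in $u$.

We first compare $u$ with $v$ on $F$. For $x\in F$ and $z\in B$, let $I(x,z)$ be the integral of $|\nabla u|\one_\Omega$ over $[x,x+hz]$. Let $S(x,z)^2$ be the sum of $u^2$ over the points of $\del\Omega$ on this segment. For almost every $(x,z)$,
\[
|u(x)-\tilde u(x+hz)|\le I(x,z)+2S(x,z)\one_{Z_h(x)}(z).
\]
For $z\notin Z_h(x)$ this follows by integration along the segment. Otherwise use $|u(x)|\le S$ and, if $x+hz\in\Omega$, integrate from $x+hz$ back to the first boundary point. For fixed $z\in B$ we have $|z_d|\ge1$, so $\int_FI^2\de x\le Ch\,\CE(u)$, and $\int_FS^2\de x\le C\int u^2\de\mu$ by \eqref{eq:slice}. The Cauchy--Schwarz inequality in $z$ and (F3) give
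\begin{equation}\label{eq:uv}
\|u-v\|_{\RL^2(F)}\le C\eps\,\sigma^{-1/2}\CE(u)^{1/2}+o(1)\|u\|_{\RL^2(\mu)} .
\end{equation}

Next we estimate $\nabla v$ on $P=\bigcup_{q\in\CQ}q\times(-a,0)$. On almost every coordinate line, $\tilde u$ is absolutely continuous except for jumps of size at most $|u|$ at the points of $\del\Omega$. By \eqref{eq:slice}, the distributional gradient of $\tilde u$ is therefore $\one_\Omega\nabla u$ plus a measure dominated by $C|u|\mu$. Thus $\nabla v$ is a mollification of $\one_\Omega\nabla u$ plus an error bounded by
\[
C\int k(x,y)|u(y)|\de\mu(y),\qquad k(x,y)=h^{-d}\phi\big((y-x)/h\big).
\]
For $x\in P$, the support of $k(x,\cdot)$ lies in $\{y_d\le-h\}$ and within distance $Ca$ of $F$. As $a/h$ is fixed, (F2) gives $\sup_{x\in P}\int k\de\mu(y)=o(\sigma)$. Since $\int k\de x=1$, the Schur test yields
\begin{equation}\label{eq:gradv}
\|\nabla v\|_{\RL^2(P)}\le(1+C\eps)\CE(u)^{1/2}+o(\sigma^{1/2})\|u\|_{\RL^2(\mu)} .
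\end{equation}

Finally, consider the box $q\times(-a,0)$ with the Steklov condition on $q$ and the Neumann condition elsewhere. Its eigenvalues are $\sigma|\xi|\tanh(R|\xi|)$, where $\xi\in\frac\pi R\{0,1,\dots\}^n$. For large $R$, at most $(c_n+\eps)R^n$ of them are below $\sigma$. By \eqref{eq:cubes}, at most $(W+C\eps)\sigma^n$ linear conditions on $u$ therefore ensure that $\sigma\int_Fv^2\de x\le\int_P|\nabla v|^2$. Combining this with \eqref{eq:uv} and \eqref{eq:gradv} proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:red}}
The lower bound on $N(\sigma)$ follows from Lemma \ref{lem:low}. Since $\|u\|_1\le\|u\|_\sigma$ and $\CN(\delta/\sigma;E)\le(D(E)+o(1))(\sigma/\delta)^n$, (ii) implies (iii).

Assume (iii). Take $\eps<\min(\delta,\eta)$ and $E=\del\Omega\setminus F$. Adding the inequalities of (iii) and of Lemma \ref{lem:up} gives
\[
(1-2\delta)\,\sigma\int u^2\de\mu\le(1+C\delta)\,\CE(u)
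\]
on a subspace of codimension at most $(W+C\delta)\sigma^n$. Hence $N((1-C\delta)\sigma)\le(W+C\delta)\sigma^n$ for large $\sigma$, and (i) follows.

Assume (i), and let $\Phi=(1-\Lambda/\sigma)_+$. Then
\[
\tr\Phi=\sigma^{-1}\int_0^\sigma N(s)\de s=(W/d+o(1))\sigma^n .
\]
Let $Q$ be the orthogonal projection in $\RL^2(\mu)$ onto the span of the functions from Lemma \ref{lem:low}. That lemma gives $\tr(Q\Phi Q)\ge(W/d-C\eps)\sigma^n$ and $\|\one_EQ\|_{S_2}^2\le C\mu(E)\sigma^n$. Hence $\|(1-Q)\Phi^{1/2}\|_{S_2}^2\le C\eps\sigma^n$, and
\[
\tr(\one_E\Phi\one_E)\le2\|\one_EQ\|_{S_2}^2+2\|(1-Q)\Phi^{1/2}\|_{S_2}^2\le C(\mu(E)+\eps)\sigma^n .
\]
For $0<\delta<1/2$ the spectral theorem gives
\[
TT^*=(1+\Lambda)^{-1}\le\one_{[0,\delta\sigma)}(\Lambda)+\frac2{\delta\sigma}\Phi+\frac2\sigma .
\]
Therefore $\CN(3/\sigma;E)\le N(\delta\sigma)+2\delta^{-1}\tr(\one_E\Phi\one_E)$. Letting $\sigma\to\infty$ and then $\eps\to0$, we get $D(E)\le C(\delta^n+\delta^{-1}\mu(E))$. This proves (ii).\qed

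\section{Spectral asymptotics and capacity}\label{sec:cap}

\subsection{An estimate for the counting function}
Fix $\sigma\ge1$ and a Borel set $E\subset\del\Omega$. Let
\[
\Theta_\sigma(E)=\sup\sum_j\Big(\frac{\mu(K_j)}{\cp_\sigma K_j}\Big)^d,
\]
where the supremum is over finite disjoint families in $E$. In this subsection we assume that it is finite. Call a compact set $K\subset E$ a \emph{$t$-trap} if $\mu(K)>t\cp_\sigma K$. The maximal number $P(t)$ of disjoint $t$-traps is at most $\Theta_\sigma(E)t^{-d}$.

We first turn this bound into a super-Poincar\'e inequality in the sense of Wang \cite{Wan}. The construction of the density resembles Pisier's factorisation theorem \cite{Pis}, and the truncation argument is due to Maz'ya \cite{Maz}.

\begin{lemma}\label{lem:super}
For every $t>0$ there is $h\ge0$ on $E$, with $\int h\de\mu\le P(t)$, such that
\[
\int_Eu^2\de\mu\le32t\|u\|_\sigma^2+4\Big(\int_E|u|\sqrt h\de\mu\Big)^2,\qquad u\in\CW .
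\]
\end{lemma}

\begin{proof}
The measures of $t$-traps are bounded away from zero. Otherwise we could remove a very small trap from $P(t)$ disjoint ones and, by inner regularity, obtain $P(t)+1$ disjoint traps.

Choose $t$-traps $K_1,K_2,\dots$ successively, each disjoint from the previous ones and of measure at most twice the infimum over all available choices. The process stops after $p\le P(t)$ steps. Put $h=\sum_i\one_{K_i}/\mu(K_i)$ and $\nu=h\mu$.

We claim that every $2t$-trap $K$ has $\nu(K)>1/4$. Let $j$ be the first index with $\mu(K_j)>2\mu(K)$, or $j=p+1$ if there is none. By construction, $K\setminus\bigcup_{i<j}K_i$ contains no $t$-trap. Its measure is therefore at most $t\cp_\sigma K<\mu(K)/2$. Hence
\[
\nu(K)\ge\sum_{i<j}\frac{\mu(K\cap K_i)}{2\mu(K)}>\frac14 .
\]

Let $I=\int_E|u|\sqrt h\de\mu$ and $Y=\{x\in E:|u|>4I\sqrt h\}$. Then $\int_{E\setminus Y}u^2\de\mu\le4I^2$. Moreover $\nu(Y)\le1/4$, so $Y$ contains no $2t$-trap. For $k\in\mathbb Z$ let $u_k=\min\{(|u|-2^{k-1})_+,2^{k-1}\}$. Testing the capacity with $2^{1-k}u_k$, we find
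\[
\int_Yu^2\de\mu\le\sum_k4^{k+1}\mu\big(Y\cap\{|u|\ge2^k\}\big)\le32t\sum_k\|u_k\|_\sigma^2\le32t\|u\|_\sigma^2 .\qedhere
\]
\end{proof}

The next step adapts the heat trace method of Li and Yau \cite{LY}, in the abstract form developed by Levin and Solomyak \cite{LS} and by Grigor'yan and Yau \cite{GY}. Let $T_{\sigma,E}$ be $\one_ET$ regarded as a map $(H,\|\cdot\|_\sigma)\to\RL^2(E,\mu)$, and put $G_{\sigma,E}=T_{\sigma,E}T_{\sigma,E}^*$.

\begin{lemma}\label{lem:count}
For every $s>0$, the inequality $\int_Eu^2\de\mu\le s\|u\|_\sigma^2$ holds on a subspace of $\CW$ of codimension at most $C_d\,\Theta_\sigma(E)s^{-d}$.
\end{lemma}

\begin{proof}
The operator $A=G_{\sigma,E}^{-1}$ has the closed quadratic form $q(f)=\min\{\|u\|_\sigma^2:T_{\sigma,E}u=f\}$. Approximate a minimiser by $u_k\in\CW$ and take a weak limit of a subsequence of $|u_k|$. This gives $q(|f|)\le q(f)$. By the Beurling--Deny criterion \cite[Theorem 1.3.2]{Dav}, $e^{-sA}$ preserves positivity.

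Let $f_j$ be the $\RL^2$-normalised indicators of a finite partition of $E$, and put $Z(s)=\sum_j\|e^{-sA}f_j\|^2$. Then $Z'(s)=-2\sum_jq(e^{-sA}f_j)$. With $h$ from Lemma \ref{lem:super}, Bessel's inequality gives
\[
\sum_j\langle e^{-sA}f_j,\sqrt h\rangle^2\le\|e^{-sA}\sqrt h\|^2\le P(t).
\]
Lemma \ref{lem:super} extends to $H$ by continuity. Applying it to the minimisers for the nonnegative functions $e^{-sA}f_j$ and summing, we obtain
\[
Z(s)\le-16tZ'(s)+4\Theta_\sigma(E)t^{-d}\qquad\text{for all }s,t>0 .
\]
The choice $t=s/(16(d+1))$ gives $(s^{d+1}Z)'\le C_d\Theta_\sigma(E)$. As $Z$ is bounded, $Z(s)\le C_d\Theta_\sigma(E)s^{-d}$. Refining the partition gives the same bound for $\tr e^{-2sA}$. Finally, $G_{\sigma,E}$ has at most $e^2\tr e^{-2sA}$ eigenvalues above $s$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cap}}
The lower bound is part of Proposition \ref{prop:red}.

\emph{(b) implies (a).} We claim that $\limsup_{\sigma\to\infty}\sigma\Theta_\sigma(E)\to0$ as $\mu(E)\to0$. Otherwise there is $c>0$ for which we can choose inductively $\sigma_k\ge k$ and finite disjoint families $\mathcal K_k$ such that
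\[
\sigma_k\sum_{K\in\mathcal K_k}\Big(\frac{\mu(K)}{\cp_{\sigma_k}K}\Big)^d>c,\qquad
\sum_{K\in\mathcal K_{k+1}}\mu(K)\le\frac14\min_{K\in\mathcal K_k}\mu(K).
\]
The later families cover at most a third of each $K\in\mathcal K_k$. Replace $K$ by a compact subset that avoids them and has at least half its measure. This does not increase capacities, so the new sets together form a disjoint family violating (b). The claim follows. Lemma \ref{lem:count} with $s=\delta/\sigma$ now gives condition (iii) of Proposition \ref{prop:red}.

\emph{(a) implies (b) and, if $d\ge3$, (c).} Given a disjoint family, let $E=\bigcup_{j>j_0}K_j$. By Proposition \ref{prop:red}, $D(E)\to0$ as $j_0\to\infty$. The functions $f_j=\mu(K_j)^{-1/2}\one_{K_j}$, $j>j_0$, are orthonormal. If $u\ge1$ on $K_j$, then $\mu(K_j)^{1/2}\le\langle T_{\sigma,E}u,f_j\rangle\le\|u\|_\sigma\|T_{\sigma,E}^*f_j\|_\sigma$. Hence
\begin{equation}\label{eq:diag}
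\mu(K_j)/\cp_\sigma K_j\le\langle G_{\sigma,E}f_j,f_j\rangle .
\end{equation}
By the min-max principle, the eigenvalues of $G_{\sigma,E}$ are bounded by $1/\sigma$ and by those of $G_{1,E}$. Jensen's inequality gives
\[
\sum_{j>j_0}\Big(\frac{\mu(K_j)}{\cp_\sigma K_j}\Big)^d\le\tr G_{\sigma,E}^d\le d\int_0^{1/\sigma}t^n\CN(t;E)\de t\le\frac{d\,D(E)+o(1)}\sigma .
\]
The first $j_0$ terms contribute at most $j_0\sigma^{-d}$, and (b) follows.

Now let $n\ge2$ and $D'>D(E)$. The $k$-th eigenvalue of $G_{1,E}$ is at most $(D'/k)^{1/n}$ for large $k$. Suppose that $\cp_1K_j<\sigma\mu(K_j)$ for $P$ indices $j>j_0$. By \eqref{eq:diag} and Ky Fan's inequality,
\[
P/\sigma\le C'+2(D')^{1/n}P^{1-1/n},
\]
with $C'$ independent of $P$ and $\sigma$. Thus $P\le\max\{2C'\sigma,4^nD'\sigma^n\}$, and (c) follows.

\emph{(c) implies (b).} We have $\mu(K_j)/\cp_\sigma K_j\le\min\{1/\sigma,\mu(K_j)/\cp_1K_j\}$. The sum in (b) is therefore at most $d\int_0^{1/\sigma}t^n\,\#\{j:\mu(K_j)>t\cp_1K_j\}\de t=o(1/\sigma)$.\qed

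\section{Spectral asymptotics and harmonic measure}\label{sec:surf}

\subsection{Reduction to the disc}
Let $\Omega$ be a surface with rectifiable boundary. As recalled in \cite[Section 1.2]{KLP}, it is the conformal image of a circle domain in a closed surface of constant curvature. The conformal map extends to a homeomorphism of the closures and pulls $\mu$ back to an absolutely continuous measure.

By \eqref{eq:subadd}, condition (ii) of Proposition \ref{prop:red} can be checked on one boundary curve $\Gamma$ at a time, and so can \eqref{eq:crit}. Identify a collar of $\Gamma$ conformally with $\{r_0<|z|\le1\}$, and write $z=e^{i\zeta}$, $\zeta=x+iy$. Then $\mu=\beta\de x$ on $\Gamma$, where $\beta\in\RL^1$ is the \emph{boundary conformal factor}, and $\omega$ has a smooth positive density with respect to $\mathrm dx$.

Let $H_0$ be the space of harmonic functions $U$ in the unit disc with finite energy that vanish at the centre, normed by $\|\nabla U\|_{\RL^2}$. Let $T_0U$ denote the nontangential boundary values. When $T_0:H_0\to\RL^2(\mu)$ is bounded, define $\CN_0(t;E)$ and $D_0(E)$ as in Section \ref{sec:var}, with $T_0$ in place of $T$.

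\begin{lemma}\label{lem:disc}
Let $E\subset\Gamma$. If $T_0$ is bounded, then $D(E)\le CD_0(E)$. If $T$ is compact, then $T_0$ is bounded and $D_0(E)\le CD(E)$.
\end{lemma}

\begin{proof}
If $u\in\CW$ and $\int_\Gamma u\de x=0$, then $u|_\Gamma=T_0U$ with $\|U\|_{H_0}^2\le C\CE(u)$, by conformal invariance and the trace theorem in the annulus. This gives the first claim.

For the second, let $\chi$ be a smooth cut-off supported in the collar and equal to $1$ near $\Gamma$. For harmonic polynomials $U\in H_0$ we have $\chi U\in\CW$ and $\CE(\chi U)\le C\|U\|_{H_0}^2$. Suppose that $\|U_k\|_{H_0}\to0$ while $\int_\Gamma U_k^2\de\mu=1$. Since $T$ is compact, a subsequence converges in $\RL^2(\Gamma,\mu)$ to a nonzero limit. This is impossible, because $U_k\to0$ in $\RL^2(\mathrm dx)$. Hence $U\mapsto\chi U$ extends to a bounded map $H_0\to H$, whose composition with $\one_\Gamma T$ is $T_0$.
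\end{proof}

\subsection{Dyadic arcs}
Let $J_k(x)$ be the dyadic arc of generation $k$ containing $x$, and let $m_k=2^{-k}\mu(\Gamma)$ be its measure.

\begin{lemma}\label{lem:fatou}
For every bounded family of numbers $c_J\ge0$,
\[
\limsup_{t\to0}\ t\sum_J\min\{1,\mu(J)c_J/t\}^2\le4\int_\Gamma\limsup_{k\to\infty}c_{J_k(x)}\de\mu(x).
\]
\end{lemma}

\begin{proof}
The expression on the left equals $\int\sum_k(t/m_k)\min\{1,m_kc_{J_k(x)}/t\}^2\de\mu$. Each term of the inner sum tends to $0$ with $t$. The terms with $c_{J_k(x)}\le c$ add up to at most $c\sum_k\min\{m_kc/t,\,t/(m_kc)\}\le4c$. Fatou's lemma completes the proof.
\end{proof}

Write $|J|=\int_J\mathrm dx$. For an arc $J\ne\Gamma$ with parent $\hat J$, put
\[
\ell_J=\log(|\hat J|/|J|),\qquad b_J=\mu(J)\ell_J,\qquad\text{and let}\quad\CB=\{J:\ell_J>6\}.
\]
Put also $\rho_J=a_J/\mu(J)$. By the Lebesgue differentiation theorem, $m_k/|J_k(x)|\to\beta(x)\in(0,\infty)$ for $\mu$-almost every $x$. Consequently,
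\begin{equation}\label{eq:ae}
\ell_{J_k(x)}\to\log2\quad\text{and}\quad\rho_{J_k(x)}\to0\qquad\text{for $\mu$-almost every }x .
\end{equation}
It follows that condition \eqref{eq:crit} on $\Gamma$ is equivalent to
\begin{equation}\label{eq:critb}
\#\{J\in\CB:b_J>t\}=o(t^{-1}).
\end{equation}
Indeed, for any fixed $R$, Lemma \ref{lem:fatou} and \eqref{eq:ae} show that the arcs with $\rho_J\le R$ contribute $o(t^{-1})$ to \eqref{eq:crit}, and that those with $\ell_J\le R$ contribute $o(t^{-1})$ to \eqref{eq:critb}. If $J'$ is the half of $J$ with the smaller $|J'|$, then $|\rho_J-\ell_{J'}|\le C$. So when either number is large, $J'\in\CB$ and $a_J$ is comparable to $b_{J'}$.

Let $\zeta_J=x_J+i|J|$, where $x_J$ is the midpoint of $J$ in the coordinate $x$. Define functionals on $H_0$ by
\[
L_JU=U(\zeta_J)-U(\zeta_{\hat J}).
\]
The following estimate yields both directions of Theorem \ref{thm:surf}. It is in the spirit of the tree model of the Dirichlet space \cite{ARS} and of the singular value estimates of Rochberg and Semmes \cite{RS}.

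\begin{lemma}\label{lem:S4}
Let $E\subset\Gamma$ be a Borel set and $\theta_J=\mu(J\cap E)/\mu(J)$. For finitely supported weights $w_J\in[0,1]$, the operator $X=\sum_Jw_J\one_{J\cap E}L_J:H_0\to\RL^2(\mu)$ satisfies
\[
\|X\|_{S_4}^4\le C\sum_J\theta_J(w_Jb_J)^2 .
\]
\end{lemma}

\begin{proof}
Let $\gamma(s)$, $|J|\le s\le|\hat J|$, be the point at height $s$ on the segment from $\zeta_J$ to $\zeta_{\hat J}$. It lies above $\hat J$, and $|\gamma'|\le2$. Let $B_s$ be the disc of radius $s/4$ centred at $\gamma(s)$. On the half-cylinder $\{y>0\}$ put
\[
\kappa_J=w_J\int_{|J|}^{|\hat J|}\one_{B_s}\frac{\mathrm ds}s,\qquad \mathrm d\lambda=\frac{\mathrm dx\,\mathrm dy}{y^2}.
\]
Then $\kappa_J\le1$ and $\int\kappa_J\de\lambda\le Cw_J\ell_J$. If $\kappa_J(x+iy)\ne0$, then $|\hat J|\ge4y/5$ and $x$ is within $y/3$ of $\hat J$. So at each point only a bounded number of the $\kappa_J$ of a given generation are nonzero.

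Integrate $\nabla U$ along $\gamma$ and use its mean value property on the discs $B_s$. This gives $w_JL_JU=\int y\nabla U\cdot k_J\de\lambda$ with $|k_J|\le C\kappa_J$. The map $U\mapsto y\nabla U$ is an isometry into $\RL^2(\lambda;\R^2)$, and $X$ is its composition with the integral operator $Y$ with kernel $\sum_J\one_{J\cap E}\otimes k_J$. The kernel of $Y^*Y$ is bounded by $C\sum_{I,J}\mu(I\cap J\cap E)\,\kappa_I\otimes\kappa_J$. Since dyadic arcs are nested or disjoint,
\[
\|X\|_{S_4}^2\le\|Y^*Y\|_{S_2}\le C\sum_{i\ge0}\|G_i\|_{\RL^2(\lambda\times\lambda)},\qquad
G_i=\sum_J\theta_J\mu(J)\,\kappa_J\otimes\kappa_{J^{(i)}}.
\]
Here $J^{(i)}$ is the $i$-th ancestor of $J$, and $J$ runs over the generations greater than $i$.

Grouping by generations, write $G_i=\sum_km_kf_k$ with $0\le f_k\le C$. Then
\[
G_i^2\le2\sum_km_kf_k\sum_{l\ge k}m_lf_l\le C\sum_km_k^2f_k .
\]
Put $c_J=w_Jb_J$. Integrating and using the Cauchy--Schwarz inequality, we get
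\[
\|G_i\|^2\le C2^{-i}\sum_J\theta_Jc_Jc_{J^{(i)}}\le C2^{-i/2}\sum_J\theta_Jc_J^2,
\]
because $\sum_{J:J^{(i)}=I}\theta_J=2^i\theta_I$. Summation over $i$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:surf}}
Assume \eqref{eq:critb}. Then $\sum_Jb_J^2<\infty$, so $\sum_J\one_JL_J$ converges in $S_4$ by Lemma \ref{lem:S4}. Its partial sum up to generation $k$ maps $U$ to $U(\zeta_{J_k(x)})-U(\zeta_\Gamma)$, and $\zeta_{J_k(x)}\to x$ nontangentially. Thus $T_0$ is bounded and differs from this series by an operator of rank one.

Multiply the series by $\one_E$. Each term with $\theta_Jb_J^2>t^2$ has rank one. By Lemma \ref{lem:S4}, the sum of the other terms has at most $Ct^{-2}\sum\theta_Jb_J^2$ singular values above $\sqrt t$, the last sum being taken over those terms. Hence
\[
\CN_0(t;E)\le1+C\sum_J\min\{1,\theta_J^{1/2}b_J/t\}^2 .
\]
The arcs in $\CB$ contribute to this sum at most $2t^{-2}\int_0^ts\,\#\{J\in\CB:b_J>s\}\de s=o(t^{-1})$. To the other arcs we apply Lemma \ref{lem:fatou} with $c_J=6\theta_J^{1/2}$, noting that $\theta_{J_k(x)}\to\one_E(x)$ almost everywhere. We obtain $D_0(E)\le C\mu(E)$. Weyl's law follows from Lemma \ref{lem:disc} and Proposition \ref{prop:red}.

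Conversely, assume Weyl's law, so that $T$ is compact. Let $E$ be the union of the arcs of $\CB$ of generation at least $k_0$. By \eqref{eq:ae}, $\mu(E)\to0$ as $k_0\to\infty$. Hence $D_0(E)\to0$, by Proposition \ref{prop:red} and Lemma \ref{lem:disc}. Fix $D'>D_0(E)$. The singular values of $\one_ET_0$ satisfy $s_j\le(D'/j)^{1/2}$ for large $j$.

The reproducing kernel of $H_0$ is $-\pi^{-1}\log|1-z\bar w|$. For $J\in\CB$ and $x\in J$, the element $\psi_J\in H_0$ representing $L_J$ therefore satisfies
\[
T_0\psi_J(x)=\frac1\pi\log\frac{|e^{ix}-e^{i\zeta_{\hat J}}|}{|e^{ix}-e^{i\zeta_J}|}\ge\frac1\pi\log\frac{|\hat J|/8}{2|J|}\ge\frac{\ell_J}{2\pi}.
\]
Take any $P$ arcs of $\CB$ of generation at least $k_0$ with $b_J>t$. Let $w_J=t/b_J$ for these arcs and $w_J=0$ otherwise. The operator $X$ of Lemma \ref{lem:S4} has rank at most $P$, and $\|X\|_{S_4}^4\le CPt^2$. By the trace inequality for singular values and H\"older's inequality,
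\begin{align*}
\frac{Pt}{2\pi}&\le\sum_Jw_J\int_JT_0\psi_J\de\mu=\tr(\one_ET_0X^*)\le\Big(\sum_{j\le P}s_j^{4/3}\Big)^{3/4}\|X\|_{S_4}\\
&\le C\big(C'+3(D')^{2/3}P^{1/3}\big)^{3/4}P^{1/4}t^{1/2},
\end{align*}
where $C'$ is independent of $P$ and $t$. Thus $P\le C\max\{C't^{-2/3},D't^{-1}\}$. Only finitely many arcs have generation below $k_0$, and $D'$ can be made arbitrarily small. This proves \eqref{eq:critb}.\qed

\section{Examples}\label{sec:ex}

\subsection{Domains with a trace inequality}
Let $d\ge3$ and let $\Omega$ have rectifiable boundary. Suppose that there is a finite measure $\nu$ such that
\begin{equation}\label{eq:nu}
\mu(K)\le\nu(K)^{1/n}\cp_1K\qquad\text{for all compact }K\subset\del\Omega .
\end{equation}
Then $\sum_j(\mu(K_j)/\cp_1K_j)^n<\infty$ for every disjoint family. This implies condition (c) of Theorem \ref{thm:cap}, and so Weyl's law. Taking for $\nu$ a multiple of $\mu$, we obtain the following.

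\begin{prop}
Let $d\ge3$ and let $\Omega$ have rectifiable boundary. If $\|u\|_{\RL^{q}(\mu)}\le C\|u\|_1$ on $\CW$ with $q=2(d-1)/(d-2)$, then \eqref{eq:weyl} holds.
\end{prop}

Lipschitz domains satisfy this inequality, so we recover the result of \cite{Roz} for the Laplacian.

\subsection{Domains with Sobolev boundary}
\begin{proof}[Proof of Theorem \ref{thm:sob}(1)]
In a coordinate cylinder let $\Omega=\{y<f(x)\}$ with $f\in\RW^{1,2n}(\R^n)$. Since $2n>n$, the area formula holds for the graph of $f$ \cite{MM}, so $\Omega$ has rectifiable boundary. Put
\[
L(x)=1+\sup_{z\ne x}\frac{|f(z)-f(x)|}{|z-x|}.
\]
For $n<p<2n$, Morrey's inequality gives $L\le1+C(M|\nabla f|^p)^{1/p}$, where $M$ is the Hardy--Littlewood maximal operator. Hence $L\in\RL^{2n}_{\mathrm{loc}}$.

It suffices to prove \eqref{eq:nu} for $K$ in a fixed compact part of the cylinder, since finitely many such parts cover $\del\Omega$. Let $\chi$ be a cut-off supported in the cylinder and equal to $1$ on this part. Integration along vertical lines bounds the $\RL^2$ norm of $u\in\CW$ in the cylinder by $C\|u\|_1$. Hence $\CE(\chi u)\le C\|u\|_1^2$.

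Let $K'\subset\R^n$ be the projection of $K$, and for $\lambda>0$ let $K'_\lambda=K'\cap\{L\le\lambda\}$. If this set is nonempty, then $\lambda\ge1$, and
\[
f_\lambda(x)=\sup_{z\in K'_\lambda}\big(f(z)-\lambda|x-z|\big)
\]
is $\lambda$-Lipschitz, does not exceed $f$, and equals $f$ on $K'_\lambda$. Let $u\ge1$ on $K$, and put $v(x,s)=(\chi u)(x,f_\lambda(x)-\lambda s)$ for $s>0$. The Sobolev trace inequality in the half-space gives
\[
|K'_\lambda|^{1-1/n}\le\|v(\cdot,0)\|^2_{\RL^{2n/(n-1)}}\le C\int|\nabla v|^2\le C\lambda\,\CE(\chi u).
\]
So $|K'_\lambda|\le C(\lambda\cp_1K)^{n/(n-1)}$ for all $\lambda>0$. With $\nu(K)=\int_{K'}L^{2n}\de x$, we obtain
\[
\mu(K)\le C\int_{K'}L\de x\le C\lambda(\lambda\cp_1K)^{n/(n-1)}+C\lambda^{1-2n}\nu(K).
\]
If $\mu(K)>0$, choose $\lambda^{2n-1}=\nu(K)^{1-1/n}/\cp_1K$. This gives \eqref{eq:nu} for a multiple of $\nu$.
\end{proof}

\subsection{Domains with borderline cusps}
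Let $g(s)\ge1$ be smooth for large $s$, with $0\le g'\le g/2$ and $g\to\infty$. Put $r(y)=y^2g(\log(1/y))$. Let $\Omega_g\subset\R^d$, $d\ge2$, be a bounded domain whose boundary is smooth away from the origin, and which near the origin coincides with
\[
\{(x,y)\in\R^n\times(0,\infty):|x|<r(y)\}.
\]
For slowly growing $g$, these cusps lie between the slow and the fast cusps of \cite{KLP}. The effect below parallels the non-Weyl asymptotics found by Birman and Laptev \cite{BL} for Schr\"odinger operators in the plane.

\begin{prop}\label{prop:cusp}
The Steklov spectrum of $\Omega_g$ is discrete. It satisfies \eqref{eq:weyl} if and only if $g(s)/s^{1/n}\to\infty$ as $s\to\infty$.
\end{prop}

\begin{proof}
The assumptions give $\frac32r/y\le r'\le2r/y\le Cy^{1/2}$ and $r(y)\le C/g(\log(1/y))$. For large $k$ and $m$, let $y_k=e^{-k}$ and $r_k=r(y_k)$. Let $\Omega_k$ be the part of the cusp where $y_{k+1}<y<y_k$, let $K_k$ be its lateral boundary, and let $E_m$ be the boundary of the cusp below height $y_m$. Choose a smooth domain $\Omega'_m\subset\Omega_g$ whose boundary contains $\del\Omega_g\setminus E_m$. Restriction is bounded from $H$ to $\RW^{1,2}(\Omega_m')$.

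Since $(r^n/y)'\ge\frac12r^n/y^2$, integration by parts gives $\int v^2r^ny^{-2}\de y\le16\int(v')^2r^n\de y$ for $v$ vanishing at the upper endpoint. Apply this along the curves $y\mapsto(r(y)\xi,y)$, $|\xi|<1$, after a fixed cut-off. We get $\int u^2y^{-2}\le C\|u\|_1^2$ in the cusp. On each cross-section,
\begin{equation}\label{eq:cross}
\int_{|x|=r}u^2\le C\int_{|x|<r}\big(r|\nabla u|^2+r^{-1}u^2\big).
\end{equation}
Together these inequalities yield
\begin{equation}\label{eq:tip}
\int_{E_m}u^2\de\mu\le\frac C{g(m)}\|u\|_1^2 .
\end{equation}
The trace is compact on each $\Omega'_m$, so $T$ is compact and the spectrum is discrete.

A bump function of $y$ supported in $(y_{k+1},y_k)$ satisfies $\|u\|_1^2\le Cg(k)\int u^2\de\mu$. These functions have disjoint supports, so $\CN(c/g(k);E_m)\ge k-m$. Therefore $D(E_m)\ge c\limsup_kk/g(k)^n$ for every $m$. By Proposition \ref{prop:red}, the stated condition is necessary.

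For sufficiency, fix $\eps>0$ and take $m$ so large that $k\le\eps g(k)^n$ for $k\ge m$. Given a small $t$, let $M$ be the first index with $g(M)\ge1/t$. The contribution of $E_M$ is controlled by \eqref{eq:tip}. For $m\le k<M$ we have $k\le\eps t^{-n}$, and $\Omega_k$ is uniformly bi-Lipschitz equivalent to a cylinder of radius $r_k$ and height $y_k$. We subdivide this cylinder as follows.
\begin{itemize}
\item If $t\le r_k$, cut the layer of width $t/2$ along its lateral surface into at most $C\mu(K_k)t^{-n}$ cells, uniformly bi-Lipschitz equivalent to cubes of side $t$.
\item If $t>r_k$, cut it into at most $2(tg(k))^{-1/2}\le2(\eps t^{-n}/k)^{1/(2n)}$ cylinders of height at most $(tr_k)^{1/2}$.
\end{itemize}
If $u$ has mean zero on every piece, then $\int_{K_k}u^2\de\mu\le Ct\int_{\Omega_k}|\nabla u|^2$. In the first case this is the trace inequality in a cube. In the second it follows from \eqref{eq:cross} and the Poincar\'e inequality for convex sets. Summing over $k$ gives $D(E_m)\le C(\mu(E_m)+\eps)$, so $D(E_m)\to0$.

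For fixed $m$, the classical Weyl law and Proposition \ref{prop:red} for $\Omega'_m$ show that $D(E\setminus E_m)\to0$ as $\mu(E)\to0$. By \eqref{eq:subadd}, condition (ii) of that proposition holds for $\Omega_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sob}(2)]
Take $g(s)=s^{1/n}$ in Proposition \ref{prop:cusp}. Near the tip, the boundary is the graph of $f(x)=r^{-1}(|x|)$. Since $|\nabla f|\le y/r(y)\le|x|^{-1/2}$, it is of class $\RW^{1,p}$ for all $p<2n$.
\end{proof}

\section{Further remarks}\label{sec:rem}

\subsection{The $\RL\log\RL$ condition}\label{sec:llogl}
In the notation of Section \ref{sec:surf}, consider the sum of $\mu(J)\log(\mu(J)/|J|)$ over the arcs of generation $k$. By Jensen's inequality it is at most $\int\beta\log\beta\de x$. Passing to the next generation adds
\[
\sum_J\mu(J)\log\frac{|J|}{2\sqrt{|J'||J''|}} .
\]
Each term is nonnegative, and is at least $b_{J'}/2$ if $J'\in\CB$. So $\beta\in\RL\log\RL$ implies $\sum_{J\in\CB}b_J<\infty$, and hence \eqref{eq:critb}. Theorem \ref{thm:surf} therefore contains Weyl's law for the surfaces treated in \cite{KLP}.

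The inclusion is strict. Take a simply connected $\Omega_g\subset\R^2$ with $g(s)=s\log s$, for which \eqref{eq:weyl} holds by Proposition \ref{prop:cusp}. Ahlfors' estimate for harmonic measure in a channel \cite[Section IV.6]{GM} gives $\omega(K_k)\le C\exp(-cy_k/r_k)$. By Jensen's inequality,
\[
\int_{K_k}\beta\log\beta\de x\ge\mu(K_k)\log\frac{c\,\mu(K_k)}{\omega(K_k)}\ge\frac c{g(k)}-Cke^{-k}.
\]
The sum over $k$ diverges, so $\beta\notin\RL\log\RL$.

\subsection{Other boundaries}
Rectifiability is used in Theorem \ref{thm:cap} only through Proposition \ref{prop:red}, where it identifies the constant $W$. Lemma \ref{lem:count} holds for any nonzero finite measure on $\del\Omega$. We do not treat slits or purely unrectifiable boundary parts of positive measure, and we obtain no remainder estimates.

\end{document}
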